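\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Per}{\mathscr{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\pfof}[1]{\noindent{\em Proof of theorem \ref{#1}: }}
\newcommand{\done}{\hfill$\square$\medskip}
\renewcommand{\theenumi}{\roman{enumi}}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{Thm}[Pro]{Theorem}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{MThm}{Theorem}
\newtheorem{Qu}{Question}

\begin{document}

\title{The Plateau problem in the Heisenberg group for arbitrary closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Plateau problem, Heisenberg group, minimal surfaces, saddle surfaces}

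\begin{abstract}
We solve the Plateau problem in the three dimensional sub-Riemannian Heisenberg group without assuming that the curve or the surface is a graph. Every closed rectifiable curve bounds a Lipschitz disc of least sub-Riemannian area. Every closed curve which bounds some surface of finite area is spanned by a locally Lipschitz surface having least area among oriented surfaces of all topological types. Both solutions are limits of minimal surfaces for the Riemannian metrics approximating the Carnot-Carath\'eodory metric. The second result rests on bounds for the Euclidean area and total curvature of stable minimal surfaces which are uniform along this approximation. The same method shows that every X-minimal set in the sense of Garofalo and Nhieu has locally finite Euclidean perimeter.
\end{abstract}

\maketitle

\section{Introduction}

In Euclidean space, the problem of spanning a curve by a surface of least area has been solved at three levels of generality. Haar treated graphs whose boundary values have bounded slope. Douglas and Rad\'o found a least area disc for every rectifiable Jordan curve. Federer and Fleming then removed the restriction on the topology of the surface. In the Heisenberg group, the theorems which produce an actual surface have remained at the level of graphs. This paper supplies the other two levels.

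We identify the Heisenberg group $H$ with $\R^3$, so that
\[X=\partial_x-y\partial_z,\qquad Y=\partial_y+x\partial_z\]
are left invariant. These fields span the kernel of the contact form
\[\theta=dz+y\,dx-x\,dy,\]
and declaring them orthonormal defines the Carnot-Carath\'eodory metric. That metric is the limit, as $\lambda\ra\infty$, of the left invariant Riemannian metrics
\[g_\lambda=dx^2+dy^2+\lambda^2\theta^2.\]
A surface $S$ with Euclidean unit normal $n$ and Euclidean area measure $\sigma$ has sub-Riemannian area
\[E(S)=\int_S\big((X\cdot n)^2+(Y\cdot n)^2\big)^{1/2}\,d\sigma .\]
Up to a constant, this is its three dimensional spherical Hausdorff measure for the Carnot-Carath\'eodory metric. Pauls \cite{Pauls} raised the following question.

\medskip
\noindent{\bf Plateau Problem in $H$: }{\em Is every closed curve in $H$ spanned by a topologically two dimensional surface which minimizes $E$?}
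\medskip

The integrand of $E$ vanishes wherever $S$ is tangent to $\ker\theta$. A bound on $E$ therefore gives no control of Euclidean area, and the classical compactness theorems for maps and for currents do not apply. Garofalo and Nhieu \cite{GN} obtained weak solutions, the {\em X-minimal sets}, by minimizing among sets of finite horizontal perimeter. Sets of finite horizontal perimeter can be very rough: even intrinsically regular boundaries may have Euclidean Hausdorff dimension $5/2$ (\cite{KS}). The main theorem of \cite{Pauls} gives a surface for a special class of curves.

\begin{Thm}[\cite{Pauls}]\label{P}
Let $\Gamma$ be the graph of a $C^{2,\alpha}$ function over the boundary of a $C^{2,\alpha}$ domain $\Omega$ in the $xy$-plane, and assume the bounded slope condition. Then $\Gamma$ bounds a graph of class $W^{1,p}\cap C^0$ which minimizes $E$ among graphs and is a limit of minimal graphs in the spaces $(H,g_\lambda)$.
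\end{Thm}

This theorem has since been refined in several ways. Cheng, Hwang and Yang \cite{CHY} found Lipschitz minimizers over p-convex domains and proved uniqueness in $W^{1,2}$. Pinamonti, Serra Cassano, Treu and Vittone \cite{PSTV} obtained a unique Lipschitz minimizer from the bounded slope condition alone, and showed that this regularity is sharp. Serra Cassano and Vittone \cite{SCV} constructed $BV$ minimizers with a relaxed boundary condition, and Moradifam and Rowell \cite{MR} gave a barrier condition under which the boundary values are attained. Monti and Vianello \cite{MVia} solved the problem for intrinsic graphs over convex domains under a smallness condition. In each of these results, both the curve and the surface are graphs.

Our first theorem places no geometric condition on the curve, which may be knotted or may cross itself. Throughout the paper, the words ``Lipschitz'' and ``rectifiable'' refer to the Euclidean metric, and $D$ is the unit disc.

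\begin{MThm}\label{A}
Every Lipschitz curve $\gamma:S^1\ra H$ extends to a Lipschitz map $f:\overline D\ra H$ such that
\[E(f)\le E(h)\quad\text{for all }h\in W^{1,2}(D,H)\cap C^0(\overline D,H)\text{ with }h|_{S^1}=\gamma.\]
Moreover, $\Lip f\le C\Lip\gamma$ with $C$ an absolute constant, and $f$ is a uniform limit of parametrizations of minimal discs in $(H,g_{\lambda_k})$, where $\lambda_k\ra\infty$.
\end{MThm}

The proof uses the fact that minimal surfaces in $(H,g_\lambda)$ have nonpositive {\em Euclidean} Gauss curvature. This allows us to parametrize them by their Euclidean intrinsic geodesics, with a Lipschitz bound that does not depend on $\lambda$.

A least area disc can have much more area than a surface of higher genus, so theorem \ref{A} answers only part of the question. For the full problem we admit all locally integral currents as competitors. Definition \ref{span} says what it means for such a current to span a curve. Every compact oriented Lipschitz surface with boundary $\gamma$ qualifies.

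\begin{MThm}\label{B}
Let $\gamma$ be a continuous closed curve in $H$ with image $\Gamma$, and let $m(\gamma)$ be the infimum of $E$ over all locally integral currents in $H\setminus\Gamma$ which span $\gamma$. Suppose $m(\gamma)<\infty$, as is the case whenever $\gamma$ is rectifiable. Then there are an oriented triangulated two-manifold $M$ and a proper, locally Lipschitz map $f:M\ra H\setminus\Gamma$ which spans $\gamma$ and satisfies
\[E(f)=m(\gamma).\]
Its image lies in the Euclidean convex hull of $\Gamma$.
\end{MThm}

If $m(\gamma)=\infty$ there is nothing to minimize, so this answers the question above for oriented surfaces. Since $f$ is proper, the solution has finite genus and finite Euclidean area away from any neighborhood of $\Gamma$. We do not prove that it is embedded, nor that its genus remains finite up to $\Gamma$. The main step is the following estimate, in which $K$ is the Euclidean Gauss curvature and $E_\lambda$ is the $g_\lambda$-area divided by $\lambda$.

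\begin{MThm}\label{C}
Let $O'\Subset O$ be bounded open subsets of $H$ and let $\lambda\ge1$. If $S$ is an oriented stable minimal surface properly immersed in $(O,g_\lambda)$, then
\[\sigma(S\cap O')+\int_{S\cap O'}|K|\,d\sigma\le C\,E_\lambda(S),\]
where $C$ depends on $O'$ and $O$ but not on $\lambda$.
\end{MThm}

The area bound also gives a regularity theorem for all of the weak solutions of Garofalo and Nhieu. We write $\Per$ for their X-perimeter.

\begin{MThm}\label{Dthm}
Let $W$ be X-minimal in a bounded open set $O\subset H$. Then $W$ has locally finite Euclidean perimeter in $O$, and
\[\sigma(\partial^*W\cap O')\le C(O',O)\,\Per(W;O)\quad\text{for every }O'\Subset O.\]
In particular, its X-perimeter is carried by a Euclidean rectifiable set.
\end{MThm}

Several of our tools have precedents. Filling a disc by shortest paths is a device of Hencl and Pratelli \cite{HP} for planar maps, and compactness of nonpositively curved discs is used by Petrunin and Stadler \cite{PS}. Testing stability with the length of a vector of Jacobi fields follows Sternberg and Zumbrun \cite{SZ}. Theorem \ref{Dthm} is analogous to the perimeter bound of Cinti, Serra and Valdinoci \cite{CSV} for stable nonlocal minimal surfaces. The closest work in $H$ is that of Chen, Kao and Lien \cite{CKL} on the isoperimetric problem. For closed stable surfaces of nearly constant positive mean curvature, they bound the $g_1$-area by a divergence identity of the same kind as (\ref{stokes}) below. They also use contact variations, and the penalization which we use in section \ref{xmin}.

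Section \ref{back} fixes notation and states the results we quote. Section \ref{discs} proves theorem \ref{A}, section \ref{est} proves theorem \ref{C}, and section \ref{all} proves theorem \ref{B}. Section \ref{cons} contains the proof of theorem \ref{Dthm} and some remaining questions.

\section{Definitions and known results}\label{back}

We use the following conventions.
\begin{itemize}
\item The group law is $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy'-yx')$. Left translations and rotations about the $z$-axis are affine maps of $\R^3$ and isometries of every $g_\lambda$.
\item We have $d\theta=-2\,dx\wedge dy$. We always take $\lambda\ge1$, so that $g_\lambda\ge g_1$.
\item Distances, lengths, convexity, volume $|\cdot|$ and reduced boundaries $\partial^*$ are Euclidean unless we say otherwise.
\item Positive constants $c,C$ may change from line to line. They never depend on $\lambda$.
\end{itemize}

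\subsection{Surface measures}

On a surface $S$, put
\[d\mu=\big((X\cdot n)^2+(Y\cdot n)^2+\lambda^{-2}(\partial_z\cdot n)^2\big)^{1/2}d\sigma,\qquad E_\lambda(S)=\mu(S).\]
Then $\lambda\,d\mu$ is the area element of $g_\lambda$, and
\begin{equation}\label{comp}
E\le E_\lambda\le E+\lambda^{-1}\sigma,\qquad E_\lambda\le C\sigma\ \text{ on bounded subsets of }H.
\end{equation}
For integer rectifiable currents, all three areas are counted with multiplicity. For a map $f$, they are defined by replacing $n\,d\sigma$ with $\partial_1f\times\partial_2f$. The identification of $E$ with spherical Hausdorff measure remains valid on rectifiable sets (combine \cite{FSS2}, \cite{Bal} and \cite{BRS}), although our proofs do not use it.

\begin{Lem}\label{lsc}
Let $f_k\ra f$ uniformly on a bounded plane domain, with bounded Lipschitz constants. Then $f_k^*\omega\ra f^*\omega$ weakly$^*$ in $L^\infty$ for each smooth $2$-form $\omega$, and $E(f)\le\liminf E(f_k)$.
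\end{Lem}

\pf The first claim is the weak continuity of Jacobian minors. The second follows because $E(f)$ is the supremum of
\[\int a\,f^*(\theta\wedge dx)+b\,f^*(\theta\wedge dy)\]
over measurable functions $a,b$ on the domain with $a^2+b^2\le1$. \done

\begin{Def}\label{span}
Let $\gamma$ be a continuous closed curve with image $\Gamma$. A locally integral $2$-current $T$ in $H\setminus\Gamma$ with bounded support {\bf spans} $\gamma$ if
\[T(d\eta)=\int_\gamma\eta\]
for every smooth $1$-form $\eta$ on $H$ which is closed near $\Gamma$. A proper locally Lipschitz map $f:M\ra H\setminus\Gamma$ spans $\gamma$ if $f_\#[M]$ does.
\end{Def}

The integral over $\gamma$ is defined using local primitives of $\eta$. Taking $\eta=0$ near $\Gamma$ shows that $\partial T=0$ in $H\setminus\Gamma$. If $\gamma$ is rectifiable, every compactly supported integral current with boundary $\gamma$, such as a cone, restricts to a spanning current.

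The X-perimeter $\Per(W;\cdot)$ of a set $W$ is the total variation of $(X\chi_W,Y\chi_W)$. We call $W$ X-minimal in $O$ if $\Per(W;O)$ is finite and cannot be decreased by changing $W$ in a compact subset of $O$. If $W$ has locally finite Euclidean perimeter, then $\Per(W;O)=E(\partial^*W\cap O)$.

\begin{Pro}[\cite{Pansu}, \cite{GN}, \cite{FSS1}, \cite{MVit}]\label{per}\
\begin{enumerate}
\item Every bounded set satisfies $|W|^{3/4}\le C\,\Per(W;H)$.
\item $\Per(\cdot\,;O)$ is lower semicontinuous in $L^1_{loc}(O)$, and a sequence of sets with bounded X-perimeter has a subsequence converging in $L^1_{loc}(O)$.
\item If $O$ is bounded and $\Per(W;O)<\infty$, there are sets $W_j$ with smooth boundary in $O$ such that $W_j\ra W$ in $L^1(O)$ and $\Per(W_j;O)\ra\Per(W;O)$.
\item If $W$ is X-minimal in $O$, then $W\cap O$ and $O\setminus W$ agree up to null sets with two disjoint open sets.
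\end{enumerate}
\end{Pro}

Part (iv) is the usual consequence of the volume density estimates for minimizers.

\subsection{Riemannian results}

Since $(H,g_\lambda)$ is a homogeneous three-manifold diffeomorphic to $\R^3$, both classical solutions of the Plateau problem are available in it.

\begin{Thm}[\cite{Morrey}, \cite{HH}, \cite{Gul}]\label{morrey}
Let $\gamma$ be a smooth embedded closed curve in $H$. Among maps in $W^{1,2}(D,H)\cap C^0(\overline D,H)$ whose boundary values are monotone reparametrizations of $\gamma$, there is one of least $g_\lambda$-area which is of class $C^1(\overline D)$ and is a smooth minimal immersion on $D$.
\end{Thm}

\begin{Thm}[see \cite{Fed}, \cite{Simon}]\label{ff}
The boundary of a compactly supported integral $2$-current also bounds a compactly supported integral current $R$ minimizing $E_\lambda$. Away from $\spt\partial R$, the current $R$ is a smooth embedded oriented minimal surface with locally constant multiplicity.
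\end{Thm}

Compactness of the support here follows from the monotonicity formula and homogeneity. We also need two facts about intrinsic geometry.

\begin{Pro}[\cite{ABB}, \cite{BH}]\label{cat}
Let $\Sigma$ be a compact Riemannian disc with $K\le0$ whose boundary is smooth, or is piecewise geodesic with angles less than $\pi$. Then $\Sigma$ is CAT$(0)$ in its length metric. In particular, shortest paths are unique, and the distance between two constant speed shortest paths is a convex function of the parameter.
\end{Pro}

\begin{Pro}[Fiala--Hartman; \cite{Har}, {\cite[Chapter 4]{SST}}]\label{fh}
Let $B_s$ be the closed metric balls about a point of a complete noncompact Riemannian surface. For almost every $s$, the ball $B_s$ is a compact surface bounded by finitely many disjoint piecewise smooth Jordan curves, whose total length $\ell(s)$ satisfies
\[\ell(s)\le\int_0^s\Big(2\pi\chi(B_t)-\int_{B_t}K\Big)dt.\]
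\end{Pro}

This applies equally to relatively compact balls in an incomplete surface, because the metric can be altered outside them.

\section{Least area discs}\label{discs}

\subsection{The saddle property}

\begin{Lem}\label{saddle}
Every minimal surface in $(H,g_\lambda)$ has $K\le0$.
\end{Lem}

\pf Where the tangent plane is not vertical, write the surface as $z=u(x,y)$ and put $p=u_x+y$, $q=u_y-x$. Then $d\mu=(\lambda^{-2}+p^2+q^2)^{1/2}dx\,dy$. As in \cite{Pauls}, the Euler--Lagrange equation is
\begin{equation}\label{mse}
(\lambda^{-2}+q^2)u_{xx}-2pq\,u_{xy}+(\lambda^{-2}+p^2)u_{yy}=0.
\end{equation}
The coefficient matrix is positive definite, so $\det D^2u\le0$. By continuity, $K\le0$ on the closure of the set of such points. On the remaining open set the surface is a vertical cylinder and $K=0$. \done

It follows that the minimizers in theorems \ref{morrey} and \ref{ff} lie in the convex hulls of their boundaries. Otherwise a large sphere would enclose the surface and touch it at an interior point, where we would have $K>0$.

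\begin{Lem}\label{param}
Let $\Sigma$ be a smooth compact Riemannian disc with $K\le0$, and let $\beta:S^1\ra\partial\Sigma$ be a homeomorphism with speed at most $L$. Then $\beta$ extends to a $CL$-Lipschitz map $\phi:\overline D\ra\Sigma$ under which almost every point of $\Sigma$ has at most one preimage. The constant $C$ is absolute.
\end{Lem}

\pf By a fixed bi-Lipschitz map, replace $\overline D$ with the square $\{|a|+|b|\le1\}$. For $|a|<1$, let $c_a:[-1,1]\ra\Sigma$ be the constant speed shortest path from $\beta(a,|a|-1)$ to $\beta(a,1-|a|)$. Set
\[\phi(a,b)=c_a\Big(\frac{b}{1-|a|}\Big).\]
The length of $c_a$ is at most $CL(1-|a|)$. By proposition \ref{cat}, the points $c_a(t)$ and $c_{a'}(t)$ are at distance at most $CL|a-a'|$. These two bounds show that $\phi$ is $CL$-Lipschitz.

Each $c_a$ is injective. Suppose that a point $p$ lies on both $c_a$ and $c_{a'}$, and let $a<e<a'$. We claim that $p$ lies on $c_e$. Suppose not. Since shortest paths are unique, $c_a\cap c_e$ is connected or empty, so one of the two parts of $c_a$ joins $p$ to $\partial\Sigma$ without meeting $c_e$. The same holds for $c_{a'}$. We obtain a path from an endpoint of $c_a$ to an endpoint of $c_{a'}$ which avoids $c_e$. This is impossible in a disc, because the endpoints of $c_e$ separate those two points on $\partial\Sigma$.

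Thus every point with two preimages lies on some $c_e$ with $e$ rational, or on $\partial\Sigma$. These curves form a null set. \done

\subsection{Passage to the limit}\

\medskip
\pfof{A} We may assume that $L=\Lip\gamma>0$. By mollification and general position, choose smooth embeddings $\gamma_k:S^1\ra H$ with $|\gamma_k'|\le2L$ and $\gamma_k\ra\gamma$ uniformly. Let $u_k$ be the disc given by theorem \ref{morrey} for $\gamma_k$ and $\lambda=k$.

Let $h$ be any competitor. The annulus $(1-s)\gamma+s\gamma_k$, $0\le s\le1$, is Lipschitz, and its Euclidean area tends to zero. Attaching it to $h$ gives a competitor for $u_k$. Since $\sigma(h)<\infty$, (\ref{comp}) yields
\begin{equation}\label{upper}
E(u_k)\le E_k(u_k)\le E(h)+k^{-1}\sigma(h)+o(1)=E(h)+o(1).
\end{equation}

Next we reparametrize. Write $u_k|_{S^1}=\gamma_k\circ\tau$, where $\tau$ is monotone, of degree one and of class $C^1$. Let $\tau_\epsilon$ be the $C^1$ diffeomorphism of $S^1$ which agrees with $\tau$ at one point and has derivative $(\tau'+\epsilon)/(1+\epsilon)$. Choose $\epsilon$ small and then $r<1$ close to $1$. Since $u_k\in C^1(\overline D)$, the curve
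\[t\mapsto u_k\big(r\,\tau_\epsilon^{-1}(t)\big)\]
has speed at most $3L$ and is within $1/k$ of $\gamma_k$.

Give the closed disc of radius $r$ the pullback by $u_k$ of the Euclidean metric. This is a smooth metric, and it has $K\le0$ by lemma \ref{saddle}. Apply lemma \ref{param} to $\beta=r\tau_\epsilon^{-1}$ and put $f_k=u_k\circ\phi$. Then $\Lip f_k\le CL$ and $f_k|_{S^1}\ra\gamma$. The area formula gives $E(f_k)\le E(u_k)$.

A subsequence of the $f_k$ converges uniformly to a $CL$-Lipschitz extension $f$ of $\gamma$. The maps $f_k$ do not depend on $h$, so lemma \ref{lsc} and (\ref{upper}) give $E(f)\le E(h)$ for every $h$. \done

\noindent{\em Remark:} For a curve as in theorem \ref{P} over a convex domain, one may take $\gamma_k=\gamma$. The disc $u_k$ then lies in $\overline\Omega\times\R$, which is foliated by vertical translates of the $g_k$-minimal graph. The maximum principle forces $u_k$ to lie in that graph, so our construction recovers the solution of \cite{Pauls}.

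\section{Uniform estimates for stable surfaces}\label{est}

Let $S$, $O'$ and $O$ be as in theorem \ref{C}, and fix an open set $O''$ with $O'\Subset O''\Subset O$. In this section, $N$ is the $g_\lambda$-unit normal of $S$, and gradients on $S$ are measured in $g_\lambda$.

The right invariant fields
\[V_1=X+2y\,\partial_z,\qquad V_2=Y-2x\,\partial_z,\qquad V_3=\partial_z\]
are Killing fields of every $g_\lambda$. Put $v_i=g_\lambda(V_i,N)$ and $v=(v_1,v_2,v_3)$. Then
\begin{equation}\label{flux}
v_i\,d\mu=(V_i\cdot n)\,d\sigma,
\end{equation}
since both sides are the contraction of $dx\wedge dy\wedge dz$ with $V_i$. The condition $g_\lambda(N,N)=1$ reads
\[(v_1-2yv_3)^2+(v_2+2xv_3)^2+\lambda^{-2}v_3^2=1.\]
These two facts give, on $S$,
\begin{equation}\label{size}
c\le|v|^2\le C(1+v_3^2),\qquad d\sigma\le C|v|\,d\mu.
\end{equation}
We study the Gauss map $G=v/|v|$.

\subsection{Contact variations}

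Multiplying $V_i$ by a cutoff function gives a variation whose cost grows with $\lambda$. We avoid this by cutting off the function $\theta(V_i)$ instead.

\begin{Lem}\label{energy}
$\displaystyle\int_{S\cap O''}|v|^2|\nabla G|^2\,d\mu\le C\,E_\lambda(S)$.
\end{Lem}

\pf For a smooth function $h$, define
\[V^h=h\,\partial_z+\tfrac12(Yh)X-\tfrac12(Xh)Y.\]
Cartan's formula gives $\mathcal L_{V^h}\theta=h_z\theta$. The fields $V_1,V_2,V_3$ correspond to $h_1=2y$, $h_2=-2x$, $h_3=1$.

Suppose $h\in C_c^\infty(O)$, and let $\Phi_s$ be the flow of $V^h$. Then $\Phi_s^*(\lambda\theta)=c_s\,\lambda\theta$, where the smooth function $c_s$ does not depend on $\lambda$. If $\zeta$ is $x\circ\Phi_s$ or $y\circ\Phi_s$, then
\[d\zeta=(X\zeta)\,dx+(Y\zeta)\,dy+(\lambda^{-1}\zeta_z)\,\lambda\theta.\]
Consider the matrix of $\Phi_s^*g_\lambda$ in the orthonormal coframe $(dx,dy,\lambda\theta)$. It is the identity at $s=0$, and by these formulas its first two $s$-derivatives are bounded independently of $\lambda$. Hence
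\begin{equation}\label{second}
\frac{d^2}{ds^2}\Big|_{s=0}E_\lambda(\Phi_s(S))\le C(h)\,E_\lambda(S).
\end{equation}
Because $S$ is minimal, the left side equals $Q(g_\lambda(V^h,N))$. Here
\[Q(\varphi)=\int_S(|\nabla\varphi|^2-q\varphi^2)\,d\mu\]
is the second variation form, and we will not need the formula for the smooth function $q$.

Choose $\chi\in C_c^\infty(O)$ equal to $1$ on $O''$, and let $\tilde v_i=g_\lambda(V^{\chi h_i},N)$. The function $|\tilde v|$ is Lipschitz with compact support, so stability gives
\[0\le Q(|\tilde v|)=\sum_{i=1}^3Q(\tilde v_i)-\int_S\big(|\nabla\tilde v|^2-|\nabla|\tilde v||^2\big)d\mu.\]
The last integrand is nonnegative. On $S\cap O''$ we have $\tilde v=v$, and there it equals $|v|^2|\nabla G|^2$. The lemma now follows from (\ref{second}). \done

\subsection{Euclidean area and total curvature}

\begin{Lem}\label{area}
$\sigma(S\cap O')\le C\,E_\lambda(S)$.
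\end{Lem}

\pf Choose $\varphi\in C_c^\infty(O'')$ with $0\le\varphi\le1$ and $\varphi=1$ on $O'$. Since $g_\lambda\ge g_1$, we have $|\nabla\varphi|\le C$. By (\ref{flux}), $v_3\,d\mu=dx\wedge dy=-\frac12d\theta$ on $S$. The form $\lambda\theta$ has unit length, so $|d\psi\wedge\theta|\le|\nabla\psi|\,d\mu$ for any function $\psi$ on $S$. Stokes' theorem gives
\begin{equation}\label{stokes}
\int_S\varphi\,\frac{v_3^2}{|v|}\,d\mu=\frac12\int_Sd(\varphi G_3)\wedge\theta\le\frac12\int_S\big(|\nabla\varphi|+\varphi|\nabla G|\big)d\mu.
\end{equation}
The right side is at most $CE_\lambda(S)$, by the Cauchy--Schwarz inequality, lemma \ref{energy} and the bound $|v|^2\ge c$. Finally, (\ref{size}) gives $d\sigma\le C(1+v_3^2/|v|)\,d\mu$. \done

\begin{Lem}\label{curv}
On $S$ we have $|K|\,d\sigma\le C\big(|v|^2|\nabla G|^2\,d\mu+d\sigma\big)$.
\end{Lem}

\pf As in lemma \ref{saddle}, it suffices to consider a point where the tangent plane is not vertical. Move this point to the origin by a left translation, and rotate about the $z$-axis, so that $S$ becomes a graph $z=u(x,y)$ with $Du(0)=(0,a)$. This isometry of $g_\lambda$ is an affine map, and it transforms $v$ by a constant matrix. The linear part of the map, this matrix and their inverses are bounded in terms of $O$. So each of the three densities in the statement changes by a bounded factor.

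Put $\omega=(\lambda^{-2}+a^2)^{1/2}$ and $\kappa=(\lambda\omega)^{-2}$. At the origin, the metric induced by $g_\lambda$ is $dx^2+\kappa^{-1}dy^2$, and $d\mu=\omega\,dx\,dy$. Equation (\ref{mse}) reads $u_{xx}=-\kappa u_{yy}$. Therefore
\[|K|\,d\sigma=\frac{u_{xy}^2+\kappa u_{yy}^2}{(1+a^2)^{3/2}}\,dx\,dy.\]
By (\ref{flux}), $v\,d\mu=\pm\xi\,dx\,dy$, where $\xi=(u_x-y,\,u_y+x,\,-1)$. At the origin $\xi=(0,a,-1)$. Keeping only the component of $\nabla\xi$ along the vector $(0,1,a)$, which is orthogonal to $\xi$, we get
\[|v|^2|\nabla G|^2\,d\mu\ge\frac{|\nabla\xi_2|^2}{\omega(1+a^2)}\,dx\,dy\ge\frac{(u_{xy}+1)^2+\kappa u_{yy}^2}{(1+a^2)^{3/2}}\,dx\,dy.\]
The lemma follows, since $u_{xy}^2\le2(u_{xy}+1)^2+2$ and $dx\,dy\le d\sigma$. \done

Lemmas \ref{energy}, \ref{area} and \ref{curv} together prove theorem \ref{C}.

\section{Surfaces of arbitrary topological type}\label{all}

\subsection{A minimizing sequence of Riemannian minimal surfaces}

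Let $\gamma$ be as in theorem \ref{B}, and choose spanning currents $T_k$ with $E(T_k)\ra m(\gamma)$. By slicing, there are $\delta_k\downarrow0$ such that the restriction $T_k'$ of $T_k$ to the complement of
\[\Gamma_k=\{p:\dist(p,\Gamma)\le\delta_k\}\]
is an integral current in $H$. Its boundary is supported in $\Gamma_k$. Put $\lambda_k=k(1+\sigma(T_k'))$, and let $R_k$ minimize $E_{\lambda_k}$ subject to $\partial R_k=\partial T_k'$. By (\ref{comp}),
\begin{equation}\label{minseq}
\limsup E_{\lambda_k}(R_k)\le m(\gamma).
\end{equation}
If $\eta$ is closed near $\Gamma$, then for large $k$
\begin{equation}\label{spank}
R_k(d\eta)=T_k'(d\eta)=T_k(d\eta)=\int_\gamma\eta.
\end{equation}
Each $R_k$ lies in the convex hull of $\Gamma_k$, so all of them lie in one closed ball $\mathbf B$.

Let $S_k$ be the disjoint union of the components of $\spt R_k\setminus\Gamma_k$, each repeated according to its multiplicity. Every compact subdomain of a component minimizes $E_{\lambda_k}$ for its own boundary, so $S_k$ is stable. By theorem \ref{C},
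\begin{equation}\label{bounds}
\limsup_{k\ra\infty}\int_{S_k\cap A}(1+|K|)\,d\sigma<\infty\quad\text{for every compact }A\subset H\setminus\Gamma.
\end{equation}

This already gives a minimizing current. To show that the limit is a surface, we will cut each $S_k$ into a locally bounded number of geodesic triangles. For the rest of this section, $S_k$ carries the metric induced by the {\em Euclidean} metric, and $B(p,s)$ is a closed intrinsic ball. It is compact when $s<\dist(p,\Gamma_k)$.

\subsection{Intrinsic balls}

The bounds (\ref{bounds}) do not exclude long thin tubes. The next lemma does.

\begin{Lem}\label{balls}
Let $p\in S_k$ and $0<r<\min\{1,\dist(p,\Gamma_k)\}$. Suppose that $\int_{B(p,r)}|K|\,d\sigma\le\Lambda$, and write $a(s)=\sigma(B(p,s))$.
\begin{enumerate}
\item For some $s\in(r/2,r)$, the ball $B(p,s)$ is a compact surface with first Betti number at most $8+2\Lambda$ and boundary length at most $8a(r)/r$.
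\item We have $a(r)\ge cr^4$, where $c$ depends only on $\Lambda$ and $\mathbf B$.
\end{enumerate}
\end{Lem}

\pf Let $b(s)=1-\chi(B(p,s))\ge0$ be the Betti number. Since $\ell\ge0$, proposition \ref{fh} gives $\int_0^rb\le r(1+\Lambda/2\pi)$. Also $\int_0^r\ell=a(r)$. Each of the two bounds in (i) therefore fails on a set of radii of measure at most $r/8$, which proves (i).

For (ii), take $s$ as in (i), and write $\Sigma=B(p,s)$, $\ell=\ell(s)$ and $\lambda=\lambda_k$.

\smallskip
\noindent{\em Step 1. If $\ell\le1$, then $\Sigma$ lies within Euclidean distance $\varrho=C\ell^{2/3}$ of $p$.}

The boundary of $\Sigma$ has at most $9+2\Lambda$ components. Fill each by the cone from one of its points, and let $Z$ be the sum of these cones. By minimality,
\[E_\lambda(\Sigma)\le E_\lambda(Z)\le C\ell^2.\]
The cycle $\Sigma-Z$ is the boundary of a compactly supported, integer valued $BV$ function $u$.

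Let $q\in\Sigma$ be at distance $t>0$ from the cones. The function $u$ jumps across $\Sigma$ at $q$. Hence, for some $j\ge1$, the point $q$ is on the boundary of one of the bounded sets $\{u\ge j\}$, $\{u\le-j\}$. Call that set $W$. By the coarea formula, $\Per(W;H)\le E(\Sigma)+E(Z)$, so proposition \ref{per}(i) gives
\[|W|\le C\ell^{8/3}.\]

Within distance $t$ of $q$, the boundary of $W$ is, up to one overall sign, a part of $\Sigma$. So it minimizes $E_\lambda$ there. Since $g_\lambda\ge g_1$, this region contains the $g_\lambda$-balls $\mathcal B_\rho$ about $q$ for $\rho<ct$. Let $V(\rho)=|W\cap\mathcal B_\rho|$, which is positive. The coarea formula gives $V'(\rho)=E_\lambda(W\cap\partial\mathcal B_\rho)$ for almost every $\rho$. Comparing $W$ with $W\setminus\mathcal B_\rho$, we find
\[V^{3/4}\le C\,\Per(W\cap\mathcal B_\rho;H)\le C\big(E_\lambda(\partial W\cap\mathcal B_\rho)+V'\big)\le2CV'.\]
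Integration gives $|W|\ge ct^4$, and therefore $t\le C\ell^{2/3}$.

Thus $\Sigma$ is covered by at most $9+2\Lambda$ Euclidean balls of radius $C\ell^{2/3}$. Since $\Sigma$ is connected, step 1 follows.

\smallskip
\noindent{\em Step 2. If $\Sigma$ lies within Euclidean distance $\varrho$ of $p$, then}
\begin{equation}\label{burago}
\frac r4\,a(r/4)\le\varrho\,a(r)+(\pi+\Lambda)\varrho^2r.
\end{equation}

This is a variant of an inequality of Burago (see \cite{BZ}), and we prove it directly. Let $\psi(q)=\frac12|q-p|^2$ on $S_k$. The tensor $\nabla^2\psi-I$ is the second fundamental form multiplied by $(q-p)\cdot n$, so its determinant is nonpositive. In other words,
\[1\le\Delta\psi-\det\nabla^2\psi.\]
Let $\mathsf T=|\nabla\psi|^2I-\nabla\psi\otimes\nabla\psi$, so that $0\le\mathsf T\le\varrho^2I$ on $\Sigma$. Bochner's formula can be written as $2\det\nabla^2\psi=K|\nabla\psi|^2-\dv\dv\mathsf T$. Hence
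\begin{equation}\label{darboux}
1\le\Delta\psi+\tfrac12\dv\dv\mathsf T+\tfrac12|K||\nabla\psi|^2.
\end{equation}

Let $d$ be the intrinsic distance from $p$, and put $\varphi=(s-d)_+$. The function $d$ is locally semiconcave away from $p$ and is of class $W^{2,1}$ near $p$. So $\nabla^2\varphi$ is a measure whose singular part $\nu$ is positive semidefinite. Its absolutely continuous part is $-\nabla^2d$ on $\Sigma$, which is negative semidefinite because $K\le0$.

The measure $\Delta\varphi$ has total integral zero. The trace of $\nu$ therefore has mass $\int_\Sigma\Delta d$, the integral being taken off the cut locus. In polar coordinates $dt^2+J^2d\vartheta^2$ we have $\Delta d\,d\sigma=J_t\,dt\,d\vartheta$ and $J_t=1+\int_0^t|K|J$. So this mass is at most $s(2\pi+\Lambda)$. Integrating (\ref{darboux}) against $\varphi$ now gives
\[\int\varphi\,d\sigma\le\varrho\,a(s)+\tfrac12\varrho^2s(2\pi+\Lambda)+\tfrac12\varrho^2s\Lambda.\]
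Since $\varphi\ge r/4$ on $B(p,r/4)$, this proves (\ref{burago}).

\smallskip
\noindent{\em Step 3. Iteration.}

Put $\Theta(r)=a(r)/r^4$. If $\Theta(r)\le1/8$, then $\ell\le8\Theta(r)r^3\le1$, and step 1 gives $\varrho\le C\Theta(r)^{2/3}r^2$. By (\ref{burago}),
\[\Theta(r/4)\le C\,\Theta(r)^{4/3}.\]
The same implication holds at all smaller radii, with the same constant. If $\Theta(r)\le\min\{1/8,C^{-3}\}$, then $\Theta(4^{-j}r)$ stays bounded as $j\ra\infty$. This is impossible, since $a(t)\sim\pi t^2$ as $t\ra0$ on a smooth surface. \done

\subsection{Geodesic triangulations}

In the triangulations below, distinct sides or corners of one triangle may be identified.

\begin{Lem}\label{tri}
Each $S_k$ has a triangulation with the following properties.
\begin{enumerate}
\item Each triangle is parametrized by a fixed plane triangle, with constant speed on each side and with Lipschitz constant at most $C$.
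\item The diameter of each triangle is at most its distance from $\Gamma$.
\item For each compact $A\subset H\setminus\Gamma$, the number of triangles meeting $A$ is bounded as $k\ra\infty$.
\end{enumerate}
\end{Lem}

\pf Put $r(p)=\frac1{100}\min\{1,\dist(p,\Gamma_k)\}$. Choose a maximal set $P\subset S_k$ for which the balls $B(p,r(p))$, $p\in P$, are disjoint. Every $q\in S_k$ is then within intrinsic distance $3r(q)$ of $P$.

For $p$ in a compact set $A\subset H\setminus\Gamma$ and $k$ large, the radii $r(p)$ are bounded below, and the balls $B(p,50r(p))$ lie in a fixed compact subset of $H\setminus\Gamma$. By (\ref{bounds}) and lemma \ref{balls}(ii), the number of points of $P$ in $A$ is bounded as $k\ra\infty$.

\smallskip
\noindent{\em Construction.} Call a shortest path from a point to the set $P$ a {\em segment}. Since $K\le0$, there are no conjugate points. So a point $q\notin P$ has finitely many segments, and near $q$ the distance to $P$ is the minimum of the same number of smooth functions, whose gradients at $q$ are distinct unit vectors. It follows that the points having at least two segments form a locally finite graph $\mathcal C$. Its vertices are the points having at least three segments, and at a vertex exactly one edge issues between any two consecutive segments.

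Each component of $S_k\setminus\mathcal C$ is a relatively compact open disc, star-shaped about a point of $P$. No edge is a closed curve without vertices. Indeed, the two discs adjacent to such an edge would form a closed surface in $\R^3$ with $K\le0$.

The segments issuing from one edge of $\mathcal C$ sweep out a geodesic quadrilateral. Its corners are the two ends of the edge and two points of $P$, not necessarily distinct. These quadrilaterals tile $S_k$. One with a corner $p\in P$ lies in $B(p,7r(p))$ and has sides of length at most $4r(p)$.

By the Gauss--Bonnet theorem, the angles of a quadrilateral sum to at most $2\pi$, so at most one of them is $\pi$ or larger. Join the corner of largest angle to the opposite corner by a shortest path within the quadrilateral. This path cannot pass through either of the other corners, and hence cannot be tangent to a side. It is therefore an interior geodesic, and it cuts the quadrilateral into two geodesic triangles.

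Each triangle has angles less than $\pi$, so it is CAT$(0)$. Parametrize it by the constant speed geodesics from one corner to the points of the opposite side. Proposition \ref{cat} gives (i). Property (ii) follows from the choice of $r(p)$.

\smallskip
\noindent{\em Counting.} For (iii), it remains to bound the number of quadrilaterals with a given corner $p\in P\cap A$. Consider the cell decomposition of $S_k$ dual to $\mathcal C$. Its vertex set is $P$. For each edge of $\mathcal C$ it has one edge, made of the two segments from an interior point of that edge. For each vertex of $\mathcal C$ it has one face, which is a disc with at least three sides.

By lemma \ref{balls}(i), there is a ball $B=B(p,s)$, with $25r(p)<s<50r(p)$, whose first Betti number $b$ is bounded independently of $k$. Let $\mathcal D$ be the complex of all closed dual cells contained in $B$, and let $n_i$ be its number of $i$-cells. It contains all dual edges at $p$, and $n_0$ is bounded by the first part of the proof.

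The map $H_1(\mathcal D)\ra H_1(B)$ is injective. To see this, suppose that a cellular cycle of $\mathcal D$ bounds a $2$-chain in $B$. The degree of that chain is constant on each open dual face and vanishes outside $B$. So the cycle bounds a combination of faces of $\mathcal D$.

Consequently $n_1-n_0-n_2\le b$. Since $3n_2\le2n_1$, we conclude that $n_1\le3(n_0+b)$. This proves (iii). \done

\subsection{The limit surface}\

\medskip
\pfof{B} If infinitely many $S_k$ are empty, then by (\ref{spank}) the empty surface spans $\gamma$. So assume that each $S_k$ is nonempty. It is then noncompact and has infinitely many triangles. List their positively oriented parametrizations as $\phi_{k,1},\phi_{k,2},\dots$, in order of nonincreasing distance from $\Gamma$.

By lemma \ref{tri}(i) and a diagonal argument, we may assume that $\phi_{k,j}\ra\phi_j$ uniformly for each $j$. Retain the index $j$ if the image of $\phi_j$ is disjoint from $\Gamma$. By lemma \ref{tri}(ii), the other triangles shrink to points of $\Gamma$.

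Let $j$ be retained. For large $k$, all triangles meeting the $j$-th one lie in a fixed compact subset of $H\setminus\Gamma$. By lemma \ref{tri}(iii) and our ordering, their indices are bounded. After a second diagonal argument, these indices and all identifications of sides and corners among them are eventually independent of $k$. These neighboring indices are themselves retained.

Glue the retained triangles according to this eventual pattern. The triangles around each vertex are arranged exactly as they are in $S_k$ for large $k$, so the result is an oriented two-manifold $M$ without boundary. Since the $\phi_{k,j}$ have constant speed on each side, they agree along the identified sides. Their limits therefore define a locally Lipschitz map $f:M\ra H\setminus\Gamma$. It is proper by lemma \ref{tri}(iii), and its image lies in the convex hull of $\Gamma$.

If a $2$-form $\omega$ vanishes near $\Gamma$, only boundedly many indices contribute to $R_k(\omega)$. Lemma \ref{lsc} then gives $R_k(\omega)\ra\int_Mf^*\omega$. By (\ref{spank}), $f$ spans $\gamma$. Applying lemma \ref{lsc} on each triangle and using (\ref{minseq}), we obtain
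\[m(\gamma)\le E(f_\#[M])\le E(f)\le\liminf E(R_k)\le m(\gamma).\]
Hence $E(f)=m(\gamma)$. \done

\section{Consequences and discussion}\label{cons}

\subsection{Regularity of X-minimal sets}\label{xmin}

We do not know that a given X-minimal set is a limit of Riemannian minimizers. As in \cite{CKL}, we force the approximation to select it by adding a volume term.

\medskip
\pfof{Dthm} Fix balls $B'\Subset B\Subset B^*\Subset O$. By a covering argument, it suffices to bound the Euclidean perimeter of $W$ in $B'$. By proposition \ref{per}(iv), there is $w\in C_c^\infty(H)$ which is negative almost everywhere on $B\cap W$ and positive almost everywhere on $B\setminus W$.

Let $W_j$ approximate $W$ in $B^*$ as in proposition \ref{per}(iii). Choose $\lambda_j$ so large that
\[E_{\lambda_j}(\partial W_j\cap\overline B)\le\Per(W_j;\overline B)+1/j.\]
Let $F_j$ minimize
\[\mathcal J_j(F)=E_{\lambda_j}(\partial^*F\cap\overline B)+\int_{F\cap B}w\]
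among sets of locally finite Euclidean perimeter in $B^*$ which equal $W_j$ outside $B$. This is a prescribed mean curvature problem in a Riemannian three-manifold. By the standard theory, $F_j$ exists and $S_j=\partial F_j\cap B$ is smooth. Comparison with $W_j$ gives
\[\Per(F_j;B^*)+\int_{F_j\cap B}w\le\Per(W_j;B^*)+\int_{W_j\cap B}w+\frac1j.\]

A subsequence of the $F_j$ converges to a set $F$ which equals $W$ outside $B$. By lower semicontinuity and the minimality of $W$, we have $\int_{F\cap B}w\le\int_{W\cap B}w$. The sign of $w$ then forces $F=W$. The inequality $\mathcal J_j(F_j)\le\mathcal J_j(W_j)$ now shows that
\[\limsup E_{\lambda_j}(S_j)\le\Per(W;B^*).\]

The surface $S_j$ is critical and stable for $\mathcal J_j$. Its second variation depends only on the normal component of the variation, and again has the form $\int(|\nabla\varphi|^2-q\varphi^2)\,d\mu$, with a different $q$. Along a fixed flow, the second derivative of the volume term is at most $C\|w\|_{C^2}$, which is the only change in (\ref{second}). The proofs of lemmas \ref{energy} and \ref{area} make no other use of minimality, so they give
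\[\sigma(S_j\cap B')\le C\big(E_{\lambda_j}(S_j)+\|w\|_{C^2}\big).\]
By lower semicontinuity, the Euclidean perimeter of $W$ in $B'$ is at most $C(\Per(W;O)+\|w\|_{C^2})$. Finally, replace $w$ by $\epsilon w$ and let $\epsilon\ra0$. \done

\subsection{Further questions}

Our estimates are interior ones and degenerate at $\Gamma$. For smooth curves, one would like a counterpart of the boundary regularity known in Euclidean space.

\begin{Qu}
If $\gamma$ is smooth and embedded, is $m(\gamma)$ attained by a compact surface of finite genus?
\end{Qu}

The surfaces $S_k$ have embedded components, but our argument does not prevent different sheets from touching in the limit.

\begin{Qu}
Is the boundary of every X-minimal set in $H$ an embedded topological surface?
\end{Qu}

\begin{thebibliography}{PSTV}

\bibitem[ABB]{ABB} S. B. Alexander, I. D. Berg and R. L. Bishop, {\em Geometric curvature bounds in Riemannian manifolds with boundary}, Trans. Amer. Math. Soc. 339 (1993), 703--716.

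\bibitem[Bal]{Bal} Z. M. Balogh, {\em Size of characteristic sets and functions with prescribed gradient}, J. Reine Angew. Math. 564 (2003), 63--83.

\bibitem[BRS]{BRS} Z. M. Balogh, M. Rickly and F. Serra Cassano, {\em Comparison of Hausdorff measures with respect to the Euclidean and the Heisenberg metric}, Publ. Mat. 47 (2003), 237--259.

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BZ]{BZ} Yu. D. Burago and V. A. Zalgaller, {\em Geometric inequalities}, Springer, 1988.

\bibitem[CKL]{CKL} W.-C. Chen, W.-T. Kao and C.-K. Lien, {\em The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.

\bibitem[CHY]{CHY} J.-H. Cheng, J.-F. Hwang and P. Yang, {\em Existence and uniqueness for p-area minimizers in the Heisenberg group}, Math. Ann. 337 (2007), 253--293.

\bibitem[CSV]{CSV} E. Cinti, J. Serra and E. Valdinoci, {\em Quantitative flatness results and BV-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019), 447--504.

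\bibitem[Fed]{Fed} H. Federer, {\em Geometric measure theory}, Springer, 1969.

\bibitem[FSS1]{FSS1} B. Franchi, R. Serapioni and F. Serra Cassano, {\em Meyers--Serrin type theorems and relaxation of variational integrals depending on vector fields}, Houston J. Math. 22 (1996), 859--890.

\bibitem[FSS2]{FSS2} B. Franchi, R. Serapioni and F. Serra Cassano, {\em Rectifiability and perimeter in the Heisenberg group}, Math. Ann. 321 (2001), 479--531.

\bibitem[GN]{GN} N. Garofalo and D.-M. Nhieu, {\em Isoperimetric and Sobolev inequalities for Carnot-Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996), 1081--1144.

\bibitem[Gul]{Gul} R. D. Gulliver, {\em Regularity of minimizing surfaces of prescribed mean curvature}, Ann. of Math. 97 (1973), 275--305.

\bibitem[Har]{Har} P. Hartman, {\em Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964), 705--727.

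\bibitem[HH]{HH} E. Heinz and S. Hildebrandt, {\em Some remarks on minimal surfaces in Riemannian manifolds}, Comm. Pure Appl. Math. 23 (1970), 371--377.

\bibitem[HP]{HP} S. Hencl and A. Pratelli, {\em Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms}, J. Eur. Math. Soc. 20 (2018), 597--656.

\bibitem[KS]{KS} B. Kirchheim and F. Serra Cassano, {\em Rectifiability and parameterization of intrinsic regular surfaces in the Heisenberg group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 871--896.

\bibitem[MVia]{MVia} R. Monti and G. Vianello, {\em Plateau's problem for intrinsic graphs in the Heisenberg group}, arXiv:2507.17714.

\bibitem[MVit]{MVit} R. Monti and D. Vittone, {\em Height estimate and slicing formulas in the Heisenberg group}, Anal. PDE 8 (2015), 1421--1454.

\bibitem[MR]{MR} A. Moradifam and A. Rowell, {\em Existence and structure of P-area minimizing surfaces in the Heisenberg group}, J. Differential Equations 342 (2023), 325--342.

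\bibitem[Mor]{Morrey} C. B. Morrey, {\em The problem of Plateau on a Riemannian manifold}, Ann. of Math. 49 (1948), 807--851.

\bibitem[Pan]{Pansu} P. Pansu, {\em Une in\'egalit\'e isop\'erim\'etrique sur le groupe de Heisenberg}, C. R. Acad. Sci. Paris S\'er. I Math. 295 (1982), 127--130.

\bibitem[Pau]{Pauls} S. D. Pauls, {\em Minimal surfaces in the Heisenberg group}, Geom. Dedicata 104 (2004), 201--231.

\bibitem[PS]{PS} A. Petrunin and S. Stadler, {\em Metric-minimizing surfaces revisited}, Geom. Topol. 23 (2019), 3111--3139.

\bibitem[PSTV]{PSTV} A. Pinamonti, F. Serra Cassano, G. Treu and D. Vittone, {\em BV minimizers of the area functional in the Heisenberg group under the bounded slope condition}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 14 (2015), 907--935.

\bibitem[SCV]{SCV} F. Serra Cassano and D. Vittone, {\em Graphs of bounded variation, existence and local boundedness of non-parametric minimal surfaces in Heisenberg groups}, Adv. Calc. Var. 7 (2014), 409--492.

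\bibitem[SST]{SST} K. Shiohama, T. Shioya and M. Tanaka, {\em The geometry of total curvature on complete open surfaces}, Cambridge University Press, 2003.

\bibitem[Sim]{Simon} L. Simon, {\em Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[SZ]{SZ} P. Sternberg and K. Zumbrun, {\em A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces}, J. Reine Angew. Math. 503 (1998), 63--85.

\end{thebibliography}

\end{document}
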